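\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{quest}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\G}{\Gamma}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\St}{st}
\DeclareMathOperator{\supp}{supp}
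\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Finite extensions of semihyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that semihyperbolicity, in the sense of Alonso and Bridson, does not pass to finite extensions. There is a torsion-free group of type $F$ that has a semihyperbolic subgroup of index two, but is not even bicombable.

We also construct a semihyperbolic group with infinitely many conjugacy classes of finite subgroups.

Both results follow from one criterion. Let a finite group $Q$ act on a finite simplicial complex $K$, and let $BB_L$ be the Bestvina--Brady group of the barycentric subdivision $L$ of $K$. Then $(BB_L\rtimes Q)\times\Z^2$ is semihyperbolic if and only if the fixed set in $K$ of each subgroup of $Q$ is empty or contractible.
\end{abstract}

\maketitle

\section{Introduction.}

We are concerned with two questions on the interplay between finite groups and coarse non-positive curvature.

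\begin{quest}\label{Q1}
If a group has a semihyperbolic subgroup of finite index, is it itself semihyperbolic?
\end{quest}

\begin{quest}\label{Q2}
Does every semihyperbolic group have finitely many conjugacy classes of finite subgroups?
\end{quest}

A finitely generated group is \emph{bicombable} if its pairs of elements can be joined by paths, equivariantly, so that paths with nearby endpoints fellow-travel. It is \emph{semihyperbolic} if these paths can be taken to be uniform quasi-geodesics (Definition~\ref{bicombing defn}). Alonso and Bridson introduced the latter class in \cite{AB95}; see also \cite[Section~III.$\G$.4]{BH99}. It contains all $\CAT$ groups, all biautomatic groups, and all hierarchically hyperbolic groups \cite{HHP23}, among them mapping class groups \cite{DMS23}.

Semihyperbolicity passes to subgroups of finite index. The difficulty in the other direction is equivariance: an overgroup inherits a system of paths, but it need not preserve it. Cocompactly cubulated groups and hierarchically hyperbolic groups are known not to be closed under finite extensions \cite{Hag14,PS23}, but the counterexamples given there are crystallographic, hence semihyperbolic. Bridson has shown that combable groups need not be bicombable \cite{Bri03}. To our knowledge, Question~\ref{Q1} has been open since the class was defined. Versions of it for biautomatic and $\CAT$ groups appear in \cite{ECH92} and \cite{AHV26}; we do not address these.

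Question~\ref{Q2} has a positive answer for $\CAT$ groups \cite[Corollary~II.2.8]{BH99} and for hierarchically hyperbolic groups \cite{HHP23}. Both proofs rest on a fixed point theorem for finite groups, and we know of no earlier answer in general.

We answer both questions in the negative.

\begin{thmintro}\label{extension intro}
There exists a torsion-free group $G$ of type $F$ such that:
\begin{enumerate}
\item $G$ has a semihyperbolic subgroup of index $2$;
\item the centraliser of some element of $G$ is not finitely presented, so $G$ is not bicombable.
\end{enumerate}
In particular, neither semihyperbolicity nor bicombability is invariant under commensurability, or under quasi-isometry.
\end{thmintro}

\begin{thmintro}\label{torsion intro}
There exists a semihyperbolic group containing infinitely many conjugacy classes of subgroups isomorphic to the alternating group $A_5$. In particular, it has no cocompact classifying space for proper actions.
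\end{thmintro}

Our use of fixed subgroups has a precedent in Fioravanti's study of coarse-median preserving automorphisms \cite{Fio24}. There, a cubulation extends to a finite-index overgroup as soon as the overgroup preserves the induced coarse median \cite[Corollary~G]{Fio24}. Moreover, fixed subgroups can detect automorphisms that do not preserve it. If an automorphism preserves the coarse median, its fixed subgroup is again cubulated \cite[Theorem~B]{Fio24}. If not, its fixed subgroup can be a Bestvina--Brady group times $\Z$, with poor finiteness properties \cite[Example~4.13]{Fio24}.

A similar test applies with bicombings in place of coarse medians (Section~\ref{fix sect}). The bad automorphisms in \cite{Fio24} have infinite order, whereas Question~\ref{Q1} calls for one of finite order. We obtain it by taking the ambient group to be a Bestvina--Brady group as well. For the resulting groups, fixed subgroups turn out to be the \emph{only} obstruction.

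Given a finite flag complex $L$, let $BB_L$ be the kernel of the homomorphism from the right-angled Artin group $\A_L$ to $\Z$ that takes every standard generator to $1$ \cite{BB97}. Simplicial automorphisms of $L$ act on $BB_L$.

\begin{thmintro}\label{main intro}
Let a finite group $Q$ act simplicially on a finite, nonempty simplicial complex $K$. Let $L$ be the barycentric subdivision of $K$, and set $G=(BB_L\rtimes Q)\times\Z^2$. The following are equivalent:
\begin{enumerate}
\item $G$ is semihyperbolic;
\item $G$ is bicombable;
\item for every subgroup $P\leq Q$, the fixed set $K^P$ is empty or contractible.
\end{enumerate}
\end{thmintro}

Taking $Q$ trivial, we see that $BB_L\times\Z^2$ is semihyperbolic whenever $K$ is contractible.

The groups $BB_L\rtimes Q$ are due to Leary and Nucinkis \cite{LN03}. They used them to show that finite extensions of groups of type $F$ can have infinitely generated centralisers and infinitely many conjugacy classes of finite subgroups. The computations of centralisers and conjugacy classes below are theirs. What is new here is the geometry, that is, the implication (3)$\Rightarrow$(1).

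\subsection{On the proof of Theorem~\ref{main intro}}

Let $\X$ be the universal cover of the Salvetti complex of $\A_L$. The group $BB_L$ acts cocompactly on the zero set $\mc{Z}$ of a height function on $\X$. A point of $\X$ can be pushed into $\mc{Z}$ along a flat, in a direction given by a point of $L$. At height $t$, changing this direction moves the image by an amount proportional to $|t|$. For this reason, $\mc{Z}$ is usually distorted in $\X$, and geodesics of $\X$ do not suffice to comb it. We proceed in three steps.

\smallskip
{\bf Step~1:} \emph{a $\CAT$ space that records the direction.} We build a space $\Y$ whose points are pairs $(x,p)$, where $x\in\X$ and $p$ is a formal linear combination of vertices of $L$. The point $x$ may only cross a hyperplane labelled $v$ while $p$ is supported on the star of $v$. The space $\Y$ is $\CAT$ provided that certain orthogonal projections commute. For a barycentric subdivision, an explicit inner product achieves this (Lemma~\ref{commuting lem}). This step needs no assumption on $K$.\smallskip
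{\bf Step~2:} \emph{pushing geodesics back to $\mc{Z}$.} We convert $p$ into a point of $L$ by obstruction theory. Contractibility is used here, and only here. If some $P\leq Q$ has no fixed point in $K$, the conversion cannot be done equivariantly using the present value of $p$ alone, as this value may be $P$--invariant. However, $p$ cannot stay close to $P$--invariant for long along a geodesic (Lemma~\ref{window lem}), so we use finitely many of its past and future values as well.

\smallskip
{\bf Step~3:} \emph{straightening.} The resulting paths fellow-travel and have linear length, but they may pause or backtrack. Two extra Euclidean directions turn any such family into a family of quasi-geodesics (Proposition~\ref{straighten prop}). This accounts for the factor $\Z^2$.

\subsection{Further questions.}

We do not know whether Step~3 is needed.

\begin{quest}
If $L$ is the barycentric subdivision of a finite contractible complex, is $BB_L$ semihyperbolic?
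\end{quest}

Our paths are not read off a finite automaton in any evident way. A positive answer to the next question would show that biautomaticity does not pass to finite extensions either.

\begin{quest}
Is there a finite contractible complex $K$ such that $BB_L\times\Z^2$ is biautomatic, and some finite group acts on $K$ with nonempty, non-contractible fixed set?
\end{quest}

{\bf Outline of the paper.} Section~\ref{prelim sect} sets up notation. Section~\ref{fix sect} deals with fixed subgroups and proves that (2) implies (3) in Theorem~\ref{main intro}. Step~1 is carried out in Section~\ref{space sect}, and Steps~2 and~3 in Section~\ref{combing sect}. Theorems~\ref{extension intro} and~\ref{torsion intro} are deduced in Section~\ref{examples sect}.

\section{Preliminaries.}\label{prelim sect}

\subsection{Bicombings.}

\begin{defn}\label{bicombing defn}
Let $G$ be a finitely generated group with a word metric $d$. A \emph{bicombing} of $G$ is a family of maps $\gamma_{f,g}\colon\N\to G$, for $f,g\in G$, such that:
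\begin{enumerate}
\item $\gamma_{f,g}(0)=f$, and there is $T_{f,g}\in\N$ with $\gamma_{f,g}(t)=g$ for all $t\geq T_{f,g}$;
\item $\gamma_{hf,hg}(t)=h\gamma_{f,g}(t)$ for all $h\in G$;
\item for some constant $k$, we have $d(\gamma_{f,g}(t),\gamma_{f',g'}(t'))\leq k\,[d(f,f')+d(g,g')+|t-t'|]$ throughout.
\end{enumerate}
We say that $G$ is \emph{bicombable} if it has a bicombing. It is \emph{semihyperbolic} if, in addition, we can arrange that the restrictions of the $\gamma_{f,g}$ to $\{0,\dots,T_{f,g}\}$ are quasi-geodesics with uniform constants.
\end{defn}

Recall that a group is of type $F$ if it has a finite classifying space, and of type $F_{\infty}$ if it has one with finite skeleta. The second property passes to finite-index subgroups and to direct factors.

\begin{thm}[\cite{Alo92}]\label{alonso thm}
Bicombable groups are of type $F_{\infty}$. In particular, they are finitely presented.
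\end{thm}

\subsection{Barycentric subdivisions.}

Throughout the paper, $K$, $L$ and $Q$ are as in Theorem~\ref{main intro}. Let $V$ be the set of nonempty faces of $K$, each viewed as a set of vertices. Two faces are \emph{comparable} if one is contained in the other. Thus, $L$ is the flag complex with vertex set $V$ whose simplices are the chains in $V$. For $S\subseteq V$ and $v\in V$, we set:
\[S^{\perp}:=\{w\in V\mid w \text{ is comparable to every element of } S\},\qquad \St v:=\{v\}^{\perp}.\]
Note that $v\in\St v$ and $\emptyset^{\perp}=V$. We always have $S\subseteq S^{\perp\perp}$, and $S^{\perp\perp}$ increases with $S$.

Let $\R^V$ be the real vector space with basis $(e_v)_{v\in V}$. We write $\R^S$ for the span of the $e_v$ with $v\in S$, and $\supp p\subseteq V$ for the support of a vector $p$. Let $\lambda\colon\R^V\to\R$ be the sum of the coordinates. We realise $L$ in $\R^V$, as the set of non-negative vectors $p$ such that $\lambda(p)=1$ and $\supp p$ is a chain.

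Distinct faces in a chain have distinct dimensions. So, if $P\leq Q$ preserves a chain, it fixes each of its elements. It follows that the fixed set $L^P\cong K^P$ is the full subcomplex of $L$ spanned by the $P$--invariant faces.

\begin{lem}\label{apex lem}
Let $T\subseteq V$ be invariant under $P\leq Q$. Suppose that $T$ and $T^{\perp}$ are nonempty. Then there is a $P$--invariant face $m\in T^{\perp}$ that is comparable to every element of $T^{\perp}$.
\end{lem}
\begin{proof}
If the faces in $T$ have nonempty intersection, let $m$ be this intersection. It lies in $T^{\perp}$. Any $w\in T^{\perp}$ either contains an element of $T$, hence contains $m$, or is contained in all elements of $T$, hence in $m$.

Otherwise, every $w\in T^{\perp}$ contains some $u\in T$. Fix a minimal element $v\in T$. If $w\subseteq v$, then $u=w=v$ by minimality. So $v\subseteq w$ in any case, and the intersection $m$ of all faces in $T^{\perp}$ is nonempty. Each element of $T$ either contains an element of $T^{\perp}$ or is contained in all of them, so it is comparable to $m$. Thus $m$ is the least element of $T^{\perp}$.

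In both cases, $m$ is determined by $T$, so it is $P$--invariant.
\end{proof}

\subsection{The Salvetti complex and its level set.}\label{salvetti sect}

Let $\X$ be the universal cover of the Salvetti complex of $\A:=\A_L$, with its $\CAT$ metric. Its vertex set is $\A$, and the group $\A\rtimes Q$ acts on it with $Q$ fixing the identity. Edges and hyperplanes of $\X$ are labelled by elements of $V$. Transverse hyperplanes have comparable labels, and the edges in the carrier of a hyperplane labelled $v$ have labels in $\St v$. For $x\in\X$, let $\sigma(x)\subseteq V$ be the chain of labels of the smallest cube containing $x$. It is empty exactly when $x$ is a vertex.

Let $\beta\colon\X\to\R^V$ be the map that is affine on cubes and restricts to the abelianisation $\A\to\Z^V$ on vertices. We define:
\[\chi:=\lambda\circ\beta,\qquad \mc{Z}:=\chi^{-1}(0),\qquad \G:=BB_L\rtimes Q.\]
The group $\G$ preserves the \emph{height} $\chi$, and it acts properly and cocompactly on $\mc{Z}$.

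\begin{thm}[\cite{BB97}]\label{BB thm}
The following hold for every finite, nonempty flag complex $L$.
\begin{enumerate}
\item $BB_L$ is finitely generated if and only if $L$ is connected. In this case, $\mc{Z}$ is connected.
\item $BB_L$ is finitely presented if and only if $L$ is simply connected.
\item $BB_L$ is of type $F_{\infty}$ if and only if $L$ is contractible. In this case, it is of type $F$.
\end{enumerate}
\end{thm}

When $L$ is connected, we give $\mc{Z}$ the length metric induced from $\X$. It is then a proper geodesic space.

For a chain $\sigma\subseteq V$, each coset of the free abelian subgroup $\langle\sigma\rangle\leq\A$ spans a flat in $\X$, which we say is \emph{of type $\sigma$}. The map $\beta$ identifies this flat isometrically with a translate of $\R^{\sigma}$, with its standard norm. A point $x$ lies in exactly one flat of type $\sigma$ for each chain $\sigma\supseteq\sigma(x)$.

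Call a vector $\xi\in\R^V$ \emph{admissible at $x$} if $\sigma(x)\cup\supp\xi$ is a chain. We then denote by $x+\xi$ the point with $\beta(x+\xi)=\beta(x)+\xi$ in the flat of this type through $x$. Using a larger chain gives the same point. For $g\in\A$ and $\varphi\in Q$, we have $g(x+\xi)=gx+\xi$ and $\varphi(x+\xi)=\varphi x+\varphi\xi$.

\begin{lem}\label{translation lem}
Let $x(s)$ and $\xi(s)$ be $C$--Lipschitz paths in $\X$ and in $\R^V$, with the standard norm. Suppose that $\xi(s)$ is admissible at $x(s)$ for all $s$. Then the path $x(s)+\xi(s)$ is $2C$--Lipschitz.
\end{lem}
\begin{proof}
Fix $s_0$. If $s$ is close enough to $s_0$, the smallest cube containing $x(s)$ also contains $x(s_0)$, and $\supp\xi(s_0)\subseteq\supp\xi(s)$. Both sums can then be computed in one flat, so their distance is at most $2C|s-s_0|$. As this holds near every $s_0$, the lemma follows.
\end{proof}

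\section{Fixed subgroups of combing-preserving automorphisms.}\label{fix sect}

The next definition is the counterpart, for bicombings, of the notion of coarse-median preserving automorphism from \cite{Fio24}.

\begin{defn}
An automorphism $\varphi$ of $G$ \emph{preserves} a bicombing $\gamma$ if the distance between $\varphi(\gamma_{f,g}(t))$ and $\gamma_{\varphi(f),\varphi(g)}(t)$ is bounded independently of $f,g,t$.
\end{defn}

Inner automorphisms preserve every bicombing. Indeed, $h\gamma_{f,g}(t)h^{-1}$ is at distance $d(1,h)$ from $\gamma_{hf,hg}(t)$, which is at distance at most $2k\,d(1,h)$ from $\gamma_{hfh^{-1},hgh^{-1}}(t)$.

For inner automorphisms, the following is the classical argument on centralisers from \cite{GS91,AB95}. In the form given here, it follows the treatment of fixed subgroups in \cite[Section~2.6]{Fio24}.

\begin{prop}\label{fix prop}
Let $\Phi$ be a finite set of automorphisms of $G$ that preserve a bicombing $\gamma$. Then the subgroup $H=\bigcap_{\varphi\in\Phi}\Fix\varphi$ is bicombable. In particular, centralisers of finite subsets of bicombable groups are of type $F_{\infty}$.
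\end{prop}
\begin{proof}
There is a constant $C$ such that all paths $\gamma_{f,g}$ with $f,g\in H$ take values in the set
\[\Omega:=\{y\in G\mid d(y,\varphi(y))\leq C \text{ for all } \varphi\in\Phi\}.\]
The tuple $(y^{-1}\varphi(y))_{\varphi\in\Phi}$ takes finitely many values on $\Omega$. It takes the same value at $y$ and $y'$ exactly when $y'y^{-1}\in H$. Hence $\Omega$ is a finite union of cosets $Hy_i$, where we take $y_1=1$. The map $\nu\colon\Omega\to H$ given by $\nu(hy_i)=h$ is $H$--equivariant, is the identity on $H$, and moves points by a bounded amount.

Consider the paths $\nu\circ\gamma_{f,g}$ with $f,g\in H$. Their steps have bounded length in $G$, so $H$ is finitely generated. If we change $t$ by $1$, or multiply $f$ or $g$ on the right by a generator of $H$, then $\nu(\gamma_{f,g}(t))$ moves by a bounded amount in $G$. Since balls in $G$ are finite, it also moves by a bounded amount in the word metric of $H$. Thus these paths form a bicombing of $H$. The last statement follows from Theorem~\ref{alonso thm}.
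\end{proof}

\begin{lem}[cf.\ \cite{LN03}]\label{fix lem}
For $P\leq Q$, the subgroup of $\A$ fixed by $P$ is $\A_{L^P}$. Hence, the subgroup of $BB_L$ fixed by $P$ is $BB_{L^P}$.
\end{lem}
\begin{proof}
Let $g\in\A\setminus\{1\}$ be fixed by $P$. Consider the letters $v^{\pm1}$ that can begin a shortest word for $g$. They are permuted by $P$, and their underlying faces are distinct and form a chain. So $P$ fixes each of them. Removing one from the front of $g$ and arguing by induction on length, we get $g\in\A_{L^P}$. The reverse inclusion is clear.
\end{proof}

\begin{cor}\label{necessity cor}
If $\G\times\Z^2$ is bicombable, then $K^P$ is empty or contractible for every $P\leq Q$.
\end{cor}
\begin{proof}
By Proposition~\ref{fix prop}, the centraliser of $P$ is of type $F_{\infty}$. By Lemma~\ref{fix lem}, it contains $BB_{L^P}\times\Z^2$ with finite index. Hence $BB_{L^P}$ is of type $F_{\infty}$, and Theorem~\ref{BB thm}(3) applies unless $L^P$ is empty.
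\end{proof}

\section{A CAT(0) space for the Bestvina--Brady group.}\label{space sect}

This section carries out Step~1. We describe a general gluing construction, and then find the Euclidean data needed to apply it to $\X$.

\subsection{Orthogonal systems.}

Let $X$ be a locally finite $\CAT$ cube complex and let $E$ be a finite-dimensional Euclidean space.

\begin{defn}
An \emph{orthogonal system} over $X$ assigns a nonempty affine subspace $E_{\mf{w}}\subseteq E$ to each hyperplane $\mf{w}$ of $X$, so that the nearest-point projections $\pi_{\mf{w}}\colon E\to E_{\mf{w}}$ and $\pi_{\mf{u}}\colon E\to E_{\mf{u}}$ commute whenever $\mf{w}$ and $\mf{u}$ are transverse.

For a closed cube $c\subseteq X$, let $E_c$ be the intersection of the $E_{\mf{w}}$ over all hyperplanes crossing $c$, with $E_c=E$ if $c$ is a vertex. The \emph{total space} of the system is
\[Y:=\bigcup_c\, c\times E_c\subseteq X\times E,\]
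with the length metric induced from the $\ell^2$ product metric.
\end{defn}

We emphasise that nothing is required of disjoint hyperplanes.

\begin{prop}\label{total space prop}
The total space $Y$ is $\CAT$. For every convex subcomplex $X'\subseteq X$, the total space $Y'=Y\cap(X'\times E)$ of the restricted system embeds isometrically in $Y$.
\end{prop}
\begin{proof}
The gate-projection $\rho\colon X\to X'$ is a $1$--Lipschitz cubical retraction. The hyperplanes crossing $\rho(c)$ are those that cross both $c$ and $X'$. Thus $(x,q)\mapsto(\rho(x),q)$ is a retraction $Y\to Y'$ that does not increase the length of paths. This proves the second statement. Since $X$ is an increasing union of finite convex subcomplexes, it now suffices to prove the first statement when $X$ is finite.

We argue by induction on the number of hyperplanes. If there are none, then $Y=E$. Otherwise, pick a hyperplane $\mf{w}$, and write its carrier as $X_0\times[0,1]$. Removing $X_0\times(0,1)$ from $X$ leaves two convex subcomplexes $X_-$ and $X_+$, each containing a convex copy of $X_0$. Let $Y_{\pm}$ be the total spaces over $X_{\pm}$.

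If $\mf{u}$ is transverse to $\mf{w}$, then $\pi_{\mf{w}}(E_{\mf{u}})=E_{\mf{u}}\cap E_{\mf{w}}$, and the projection of $E_{\mf{w}}$ to this subspace is the restriction of $\pi_{\mf{u}}$. So the subspaces $E_{\mf{u}}\cap E_{\mf{w}}$ of $E_{\mf{w}}$ form an orthogonal system over $X_0$. Let $Y_0$ be its total space. By induction, $Y_0$ and $Y_{\pm}$ are $\CAT$. They are complete, being finite unions of closed convex Euclidean sets.

The space $Y$ is obtained by gluing $Y_-$ and $Y_+$ to the two ends of $Y_0\times[0,1]$, along the natural inclusions $Y_0\subseteq Y_{\pm}$. By the gluing theorem \cite[Theorem~II.11.1]{BH99}, we are left to show that these inclusions are isometric. Let $\rho_{\pm}\colon X_{\pm}\to X_0$ be the gate-projections, and consider the maps
\[(x,q)\mapsto(\rho_{\pm}(x),\pi_{\mf{w}}(q)).\]
They take $Y_{\pm}$ into $Y_0$, because $\pi_{\mf{w}}(E_{\mf{u}})\subseteq E_{\mf{u}}$ for every $\mf{u}$ transverse to $\mf{w}$. They are the identity on $Y_0$, and they do not increase the length of paths. This concludes the proof.
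\end{proof}

\subsection{An inner product.}

From now on, we equip $\R^V$ with the $Q$--invariant bilinear form
\[\langle e_v,e_w\rangle:=2^{|v\cap w|}-1,\]
which counts the common nonempty faces of $v$ and $w$. It is the pull-back of the standard inner product under the unitriangular map $e_v\mapsto\sum_{u\subseteq v}e_u$, so it is positive definite. We write $\|\cdot\|$ for its norm and $\dist$ for the associated distance. This change of basis is familiar from M\"obius algebras \cite{Sol67}. It makes each simplex of $L$ into an orthoscheme, much as in \cite{BM10}.

Set $W:=\ker\lambda$ and, for $v\in V$, set $W_v:=W\cap\R^{\St v}$.

\begin{lem}\label{commuting lem}
If $v,w\in V$ are comparable, the orthogonal projections of $W$ onto $W_v$ and $W_w$ commute.
\end{lem}
\begin{proof}
Say $v\subseteq w$, and let $\pi$ be the projection onto $W_w$. Since $\pi$ is self-adjoint, it suffices to show that $\pi(W_v)\subseteq W_v$. We have $W_w=D+U$, where
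\[D:=\mathrm{span}\{e_{u}-e_w\mid u\subseteq w\},\qquad U:=\mathrm{span}\{e_{u}-e_w\mid u\supseteq w\}.\]
Note that $U\subseteq W_v$.

If a face $u$ meets $w$, then $e_u-e_{u\cap w}$ is orthogonal to $e_{w'}$ for every face $w'\subseteq w$. This is because $u$ and $u\cap w$ have the same intersection with $w'$. Taking $u\supseteq w$, we see that $U\perp D$. For general $u$, it then follows that $\pi(e_u-e_{u\cap w})\in U$.

The space $W_v$ is spanned by the vectors $e_u-e_v$ with $u\in\St v$. For such $u$, the face $u\cap w$ is nonempty and lies in $\St v\cap\St w$. Hence $e_{u\cap w}-e_v\in W_v\cap W_w$, and we obtain
\[\pi(e_u-e_v)=\pi(e_u-e_{u\cap w})+(e_{u\cap w}-e_v)\in W_v.\qedhere\]
\end{proof}

\subsection{The space $\Y$.}

Let $\mf{w}$ be a hyperplane of $\X$ with label $v$. Choosing a point $x$ in its carrier, define:
\[E_{\mf{w}}:=\{q\in W\mid q+\beta(x)\in\R^{\St v}\}.\]
This does not depend on $x$, since $\beta$ is constant modulo $\R^{\St v}$ on the carrier. The vector $q_0:=\chi(x)e_v-\beta(x)$ lies in $E_{\mf{w}}$, so $E_{\mf{w}}=q_0+W_v$.

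Suppose that a hyperplane $\mf{u}$ with label $w$ is transverse to $\mf{w}$. We can choose $x$ in both carriers. Since $v\in\St w$, we then also have $E_{\mf{u}}=q_0+W_w$. By Lemma~\ref{commuting lem}, we have thus defined an orthogonal system over $\X$, with $E=W$.

Let $\Y\subseteq\X\times W$ be its total space, which is $\CAT$ by Proposition~\ref{total space prop}. The group $\G$ acts on $\Y$ by isometries:
\[g\cdot(x,q)=(gx,q-\beta(g))\ \text{ for } g\in BB_L,\qquad \varphi\cdot(x,q)=(\varphi x,\varphi q)\ \text{ for } \varphi\in Q.\]
Define $p\colon\Y\to\R^V$ by $p(x,q):=q+\beta(x)$. The following collects all that we will need.

\begin{cor}\label{Y cor}
Suppose that $L$ is connected, and let $\G$ act on $\R^V$ through $Q$.
\begin{enumerate}
\item The projection $\Y\to\X$ and the map $p$ are Lipschitz and $\G$--equivariant.
\item For $y=(x,q)\in\Y$, we have $\lambda(p(y))=\chi(x)$ and $\supp p(y)\subseteq\sigma(x)^{\perp}$.
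\item The fibre of $\Y$ over a vertex of $\X$ is convex, and $p$ maps it isometrically onto an affine hyperplane of $\R^V$.
\item The map $\iota\colon\mc{Z}\to\Y$ given by $\iota(a)=(a,-\beta(a))$ is Lipschitz and $\G$--equivariant, and $p\circ\iota=0$.
\end{enumerate}
\end{cor}
\begin{proof}
Part~(3) is Proposition~\ref{total space prop} with $X'$ a vertex. The rest follows from the definitions, since $\beta$ is Lipschitz and both $\mc{Z}$ and $\Y$ carry length metrics.
\end{proof}

\section{Constructing the bicombing.}\label{combing sect}

Here we carry out Steps~2 and~3, which are linked by the following notion.

\begin{defn}
Let a group act by isometries on a geodesic space $Z$. A \emph{Lipschitz bicombing} is an equivariant Lipschitz map $Z\times Z\times[0,+\infty)\to Z$, written $(a,b,s)\mapsto z_{ab}(s)$, such that $z_{ab}(0)=a$, and $z_{ab}(s)=b$ for $s\geq d(a,b)$.
\end{defn}

Until the end of Subsection~\ref{pushing sect}, we work under condition~(3) of Theorem~\ref{main intro}.

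\begin{ass}\label{ass}
For every $P\leq Q$, the set $K^P$ is empty or contractible. In particular, $L$ is contractible.
\end{ass}

\subsection{Windows along geodesics.}

For $a,b\in\mc{Z}$, let $y_{ab}\colon\R\to\Y$ be the unit-speed geodesic that leaves $\iota(a)$ at time $0$ and ends at $\iota(b)$, extended by constants on both sides. Let $x_{ab}$ be its projection to $\X$, and set $p_{ab}:=p\circ y_{ab}$.

By convexity of the $\CAT$ metric, moving the endpoints of a geodesic by a total amount $\delta$ moves its point at any given time by at most $2\delta$. Hence, $x_{ab}(s)$ and $p_{ab}(s)$ are Lipschitz functions of $(a,b,s)\in\mc{Z}\times\mc{Z}\times\R$. Let $k$ be a Lipschitz constant for the map $p$.

Consider the following two finite unions of linear subspaces of $\R^V$:
\[\mc{N}:=\bigcup_{v\in V}\R^{\St v},\qquad \mc{F}:=\{0\}\cup\bigcup_{P\leq Q,\ K^P=\emptyset}(\R^V)^P.\]
By Corollary~\ref{Y cor}(2), we have $p_{ab}(s)\in\mc{N}$ whenever $x_{ab}(s)$ is not a vertex.

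\begin{lem}\label{angle lem}
There exists $\eta>0$ such that $\dist(\xi,\mc{F})\geq\eta\|\xi\|$ for all $\xi\in\mc{N}$.
\end{lem}
\begin{proof}
By compactness of the unit sphere, it suffices to show that $\mc{N}\cap\mc{F}=\{0\}$. Let $\xi\in\mc{N}\setminus\{0\}$ be fixed by $P\leq Q$. The set $T=(\supp\xi)^{\perp}$ is $P$--invariant and nonempty, and $T^{\perp}\supseteq\supp\xi$ is nonempty too. Lemma~\ref{apex lem} gives a $P$--invariant face, so $K^P\neq\emptyset$.
\end{proof}

Fix an integer $n\geq\max\{2+1/\eta,\ 2k/\eta\}$ and set $J:=\{-n^2,\dots,n^2\}$. The \emph{window} of $y_{ab}$ at time $s$ is the tuple
\[\bp_{ab}(s):=\big(p_{ab}(s+j\rho/n)\big)_{j\in J}\in(\R^V)^J,\qquad\text{where } \rho=\|p_{ab}(s)\|.\]
This too is an equivariant Lipschitz function of $(a,b,s)$. It vanishes when $\rho=0$.

\begin{lem}\label{window lem}
If $\rho>0$, then $\bp_{ab}(s)/\rho$ lies in the compact, $Q$--invariant set
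\[\mc{S}:=\Big\{(p_j)_{j\in J}\ \Big|\ \|p_0\|=1,\ \ \max_j\|p_j\|\leq 1+kn,\ \ \max_j\dist(p_j,\mc{F})\geq\eta/2\Big\}.\]
\end{lem}
\begin{proof}
We drop the subscript $ab$. The first two conditions are clear. For the third, we show the following.

\smallskip
{\bf Claim:} \emph{there exists $t$ with $|t|\leq n\rho$ and $\dist(p(s+t),\mc{F})\geq\eta\rho$.}

\smallskip\noindent
\emph{Proof of Claim.} If $p(s)\in\mc{N}$, take $t=0$. Otherwise, $x(s)$ is a vertex. By Corollary~\ref{Y cor}(3), the geodesic from $\iota(a)$ to $\iota(b)$ lies over this vertex precisely during some time interval $[s_-,s_+]\ni s$, and $p$ traces a straight segment at unit speed during this interval.

We have $p(s_{\pm})\in\mc{N}$. Indeed, either $s_{\pm}$ is an endpoint of the geodesic, where $p=0$, or it is a limit of times at which $x$ is not a vertex. By convexity of the norm, one of the two vectors $p(s_{\pm})$ has norm at least $\rho$. Say this is $p(s_+)$, the other case being symmetric.

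If $s_+-s\leq n\rho$, take $t=s_+-s$ and apply Lemma~\ref{angle lem}. Otherwise, take $t=n\rho$. Then
\[p(s+t)=(1-\theta)p(s)+\xi,\qquad\text{where } \theta\in(0,1) \text{ and } \xi=\theta p(s_+)\in\mc{N}.\]
Since $\|p(s+t)-p(s)\|=n\rho$, we have $\|\xi\|\geq(n-1)\rho$. Hence $\dist(p(s+t),\mc{F})\geq\eta(n-1)\rho-\rho\geq\eta\rho$.
\hfill$\blacksquare$

\smallskip
Now, choose $j\in J$ with $|j\rho/n-t|\leq\rho/n$. Then $p(s+j\rho/n)$ is within $k\rho/n\leq\eta\rho/2$ of $p(s+t)$, which proves the lemma.
\end{proof}

\subsection{From windows to directions.}

\begin{lem}\label{carrier lem}
There is a $Q$--equivariant Lipschitz map $r\colon\mc{S}\to L\subseteq\R^V$ such that, for all $\bp=(p_j)\in\mc{S}$:
\[\supp r(\bp)\subseteq(\supp p_0)^{\perp\perp}.\]
\end{lem}
\begin{proof}
Tile $(\R^V)^J$ by a small multiple of the standard cubical grid. Let $\Sigma$ be the barycentric subdivision of the union of the closed cubes that meet $\mc{S}$. If the grid is fine enough, every $\bp\in\Sigma$ has $p_0\neq 0$, and has $p_j\notin\mc{F}$ for some $j$. The group $Q$ acts on the finite complex $\Sigma$, and the stabiliser $P_{\tau}$ of a simplex $\tau$ fixes it pointwise.

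The support of $p_0$ is constant on the interior of each simplex $\tau$; call it $S_{\tau}$. Let $C_{\tau}$ be the full subcomplex of $L$ spanned by $S_{\tau}^{\perp\perp}$. The assignment $\tau\mapsto C_{\tau}$ is equivariant, and $C_{\tau'}\subseteq C_{\tau}$ whenever $\tau'$ is a face of $\tau$.

\smallskip
{\bf Claim:} \emph{the fixed set of $P=P_{\tau}$ in $C_{\tau}$ is nonempty and contractible.}

\smallskip\noindent
\emph{Proof of Claim.} If $S_{\tau}^{\perp}=\emptyset$, then $C_{\tau}=L$. Since $P$ fixes a vector outside $\mc{F}$, the set $L^P$ is nonempty. So it is contractible by Assumption~\ref{ass}. If instead $T=S_{\tau}^{\perp}$ is nonempty, note that $T^{\perp}\supseteq S_{\tau}$ is nonempty too. Lemma~\ref{apex lem} then shows that $C_{\tau}^P$ is a cone with apex $m$.
\hfill$\blacksquare$

\smallskip
We construct an equivariant, piecewise linear map $r\colon\Sigma\to L$ with $r(\tau)\subseteq C_{\tau}$, by induction on the skeleta. Consider one simplex $\tau$ from each orbit. If $r$ has been defined on $\partial\tau$, then $r(\partial\tau)\subseteq C_{\tau}^{P_{\tau}}$ by equivariance. By the Claim and relative simplicial approximation, $r$ extends to a piecewise linear map $\tau\to C_{\tau}^{P_{\tau}}$. We then extend it equivariantly to the orbit of $\tau$. Finally, a piecewise linear map on a compact polyhedron is Lipschitz for the ambient metric, and we restrict $r$ to $\mc{S}$.
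\end{proof}

\subsection{Pushing geodesics into the level set.}\label{pushing sect}

\begin{prop}\label{lipschitz prop}
Under Assumption~\ref{ass}, the action of $\G$ on $\mc{Z}$ admits a Lipschitz bicombing.
\end{prop}
\begin{proof}
On the cone $[0,+\infty)\cdot\mc{S}$, define a $Q$--equivariant map to $\R^V$ by
\[R(\bp):=\lambda(p_0)\cdot r\big(\bp/\|p_0\|\big),\qquad R(0):=0.\]
Note that $\lambda(R(\bp))=\lambda(p_0)$.

Let us check that $R$ is Lipschitz. Consider $\bp,\bp'$ in the cone, with $\rho:=\|p_0\|\geq\rho':=\|p_0'\|>0$. Then
\[R(\bp)-R(\bp')=\lambda(p_0-p_0')\cdot r(\bp/\rho)+\lambda(p_0')\cdot\big[r(\bp/\rho)-r(\bp'/\rho')\big].\]
The map $r$ is bounded and Lipschitz, and $|\lambda(p_0')|$ is at most a constant times $\rho'$. So it suffices to observe that
\[\rho'\,\|\bp/\rho-\bp'/\rho'\|\leq\|\bp-\bp'\|+(\rho-\rho')\,\|\bp'/\rho'\|,\]
where $\rho-\rho'\leq\|p_0-p_0'\|$ and $\bp'/\rho'$ lies in the bounded set $\mc{S}$. The case $\rho'=0$ follows by continuity.

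By Lemma~\ref{window lem}, we can set $\xi_{ab}(s):=-R(\bp_{ab}(s))$. This vector is admissible at $x=x_{ab}(s)$. Indeed, writing $S=\supp p_{ab}(s)$, Corollary~\ref{Y cor}(2) gives $\sigma(x)\subseteq S^{\perp}$, while $\supp\xi_{ab}(s)$ is a chain contained in $S^{\perp\perp}$. So we can define
\[z_{ab}(s):=x_{ab}(s)+\xi_{ab}(s).\]
Its height is $\chi(x)-\lambda(p_{ab}(s))=0$, so it lies in $\mc{Z}$. The construction is $\G$--equivariant. Since $p\circ\iota=0$, we have $z_{ab}(0)=a$, and $z_{ab}(s)=b$ for $s\geq d_{\Y}(\iota(a),\iota(b))$.

Both $x_{ab}(s)$ and $\xi_{ab}(s)$ are Lipschitz functions of $(a,b,s)$. By Lemma~\ref{translation lem}, the map $z$ takes each geodesic of $\mc{Z}\times\mc{Z}\times\R$ to a path in $\mc{Z}$ whose length is at most a uniform constant times that of the geodesic. Thus $z$ is Lipschitz for the length metric of $\mc{Z}$. Since $\iota$ is Lipschitz, we obtain a Lipschitz bicombing after rescaling $s$ by a constant.
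\end{proof}

\subsection{Straightening.}

The last step applies to any group.

\begin{prop}\label{straighten prop}
Let a group $H$ act properly and cocompactly on a proper geodesic space $Z$. If the action admits a Lipschitz bicombing $z$, then $H\times\Z^2$ is semihyperbolic.
\end{prop}
\begin{proof}
The group $G=H\times\Z^2$ acts properly and cocompactly on $Z\times\R\times\R$, which we give the $\ell^1$ product metric. Consider two points $(a,a_1,a_2)$ and $(b,b_1,b_2)$, and set $\delta:=d(a,b)$. We join them by a path in four phases:
\begin{enumerate}
\item move the first real coordinate from $a_1$ to $b_1+\delta$;
\item move the second real coordinate from $a_2$ to $a_2+\delta$, while following $z_{ab}$ in $Z$;
\item move the first real coordinate from $b_1+\delta$ to $b_1$;
\item move the second real coordinate from $a_2+\delta$ to $b_2$.
\end{enumerate}
In each phase, the real coordinate moves monotonically at unit speed. Afterwards, the path is constant. These paths are $G$--equivariant. The durations of the phases are Lipschitz functions of the endpoints, so the position at time $t$ is a Lipschitz function of the endpoints and of $t$.

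Let $t<t'$ be times before the end of the fourth phase, and let $D$ be the distance between the corresponding points. If the two times belong to equal or consecutive phases, the real coordinates alone give $D\geq t'-t$.

Otherwise, we have $D\geq\delta$. Indeed, the $Z$--coordinate is $a$ in phase~(1) and $b$ in phases~(3) and~(4), and the first real coordinate differs by $\delta$ between phases~(2) and~(4). Moreover, phases~(1) and~(4) move different coordinates, while phases~(2) and~(3) last $2\delta$ in total and move the real coordinates by $2\delta$ in total. Hence $D\geq t'-t-4\delta$. Together, these inequalities give $D\geq(t'-t)/5$. So the paths are uniform quasi-geodesics.

It remains to transfer them to $G$. Fix a basepoint $o$. For $g\in G$, let $T$ be the duration of the path from $o$ to $go$. Set $\gamma_{1,g}(0)=1$, and $\gamma_{1,g}(t)=g$ for $t\geq T+1$. For the other $t\in\N$, choose $\gamma_{1,g}(t)$ so that $\gamma_{1,g}(t)o$ is an orbit point nearest to the position of the path at time $t$. Define $\gamma_{f,fg}:=f\gamma_{1,g}$. Then $\gamma_{f,g}(t)o$ is always uniformly close to the path from $fo$ to $go$ at time $t$. Since the orbit map is a quasi-isometry, $\gamma$ is a bicombing of $G$ by uniform quasi-geodesics.
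\end{proof}

\begin{proof}[Proof of Theorem~\ref{main intro}]
The implication (1)$\Rightarrow$(2) holds by definition, and (2)$\Rightarrow$(3) is Corollary~\ref{necessity cor}. Propositions~\ref{lipschitz prop} and~\ref{straighten prop} give (3)$\Rightarrow$(1).
\end{proof}

\section{The examples.}\label{examples sect}

\subsection{An extension of index two.}

The next lemma is a special case of Jones's converse to Smith theory \cite{Jon71}. We include the short construction.

\begin{lem}\label{involution lem}
There is a finite contractible simplicial complex $K$ with a simplicial involution $\varphi$ whose fixed set is connected and has fundamental group $\Z/3$.
\end{lem}
\begin{proof}
Let $K_0$ be a circle with a $2$--cell $e$ attached by a map of degree $3$. Attach two more $2$--cells $d_1,d_2$ by the identity of the circle. The resulting complex $K_1$ is simply connected. It has an involution $\varphi$ that fixes $K_0$ and swaps $d_1$ and $d_2$.

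The group $\pi_2(K_1)=H_2(K_1)$ consists of the cellular chains $ie+j_1d_1+j_2d_2$ with $3i+j_1+j_2=0$. It has a basis formed by
\[\alpha=e-2d_1-d_2,\qquad \varphi(\alpha)=e-d_1-2d_2.\]
Attach a $3$--cell along a map representing $\alpha$, and a second one along the composition of this map with $\varphi$. The resulting complex $K$ is simply connected and acyclic, hence contractible. Extending $\varphi$ so that it swaps the $3$--cells, its fixed set is still $K_0$. Using simplicial attaching maps and simplicial mapping cones, we can make $K$ and $\varphi$ simplicial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension intro}]
Take $K$ and $\varphi$ from Lemma~\ref{involution lem}, and define
\[G:=(BB_L\rtimes\langle t\rangle)\times\Z,\]
where $t$ has infinite order and acts on $BB_L$ as $\varphi$. By Theorem~\ref{BB thm}(3), the group $G$ is of type $F$, hence torsion-free. Its subgroup $BB_L\times\langle t^2\rangle\times\Z$ has index $2$. This subgroup is semihyperbolic, by Theorem~\ref{main intro} with $Q$ trivial.

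By Lemma~\ref{fix lem}, the centraliser of $t$ in $G$ is $BB_{L^{\varphi}}\times\Z^2$. Since $L^{\varphi}$ is not simply connected, Theorem~\ref{BB thm}(2) shows that this group is not finitely presented. So $G$ is not bicombable, by Proposition~\ref{fix prop}.
\end{proof}

\begin{rmk}
Finite generation can fail too. By a theorem of Oliver \cite{Oli75}, every finite complex of Euler characteristic $1$ is the fixed set of an action of $\Z/6$ on a finite contractible complex. Applying this to the disjoint union of a point and a circle, we obtain a semihyperbolic group with an automorphism of order $6$ whose fixed subgroup is not finitely generated.
\end{rmk}

\subsection{Infinitely many conjugacy classes of finite subgroups.}

We use the classical action of $A_5$ on the $2$--skeleton of the Poincar\'e homology sphere, as in \cite{FR59,LN03}.

\begin{lem}\label{A5 lem}
The group $Q=A_5$ acts on a finite simplicial complex $K$ so that $K^Q$ is empty, while $K^P$ is nonempty and contractible for every proper subgroup $P<Q$.
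\end{lem}
\begin{proof}
Start with the complete graph on $\{1,\dots,5\}$. One conjugacy class of $5$--cycles in $Q$ determines six pentagons in this graph, and we attach a $2$--cell along each. The resulting complex is the $2$--skeleton of the Poincar\'e dodecahedral space, so it is acyclic. Let $K_0$ be its barycentric subdivision.

The stabilisers of a vertex, an edge and a pentagon are $A_4$, $S_3$ and the dihedral group of order $10$, respectively. So $K_0^Q$ is empty. Up to conjugacy, the nontrivial proper subgroups of $Q$ have the following fixed sets.
\begin{itemize}
\item The subgroups of order $4$ and $12$ fix only a vertex.
\item The subgroups of order $5$ and $10$ fix only the centre of a pentagon.
\item The subgroup $\langle(123)\rangle$ fixes only the edge $\{4,5\}$. Its normaliser, of order $6$, fixes only the midpoint of this edge.
\item The involution $(12)(34)$ preserves two pentagons, and it reflects each in an axis issuing from the vertex $5$. Since it commutes with $(13)(24)$, one axis ends at the midpoint of $\{1,2\}$ and the other at the midpoint of $\{3,4\}$. Its fixed set is the union of the two axes, which is an arc.
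\end{itemize}

Let $K$ be the join of $K_0$ with a finite, nonempty set on which $Q$ acts freely. Since $K_0$ is connected and acyclic, $K$ is simply connected and acyclic, hence contractible. For every nontrivial $P\leq Q$, we have $K^P=K_0^P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torsion intro}]
Take $K$ and $Q$ from Lemma~\ref{A5 lem}. The group $G=\G\times\Z^2$ is semihyperbolic, by Theorem~\ref{main intro}.

Pick a standard generator $v\in\A$. For $i\in\Z$, consider the subgroup $Q_i:=v^iQv^{-i}$ of $\A\rtimes Q$. It lies in $\G$, which is normal in $\A\rtimes Q$. Since $L^Q$ is empty, Lemma~\ref{fix lem} shows that the identity is the only vertex of $\X$ fixed by $Q$. So the only vertex fixed by $Q_i$ is $v^i$, which has height $i$. As $\G$ preserves heights, the subgroups $Q_i$ are pairwise non-conjugate in $\G$, hence in $G$.

Finally, a group with a cocompact classifying space for proper actions has finitely many conjugacy classes of finite subgroups. So $G$ has no such space.
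\end{proof}

\end{document}
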